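# Beyond the square root in Erdős's general position problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked how many points in general position can be found among $n$ points in the plane with no four collinear. Füredi's lower bound $\Omega(\sqrt{n\log n})$ has stood since 1991. We prove the bound $n^{1/2+c}$ for rational points of polynomially bounded height, and for algebraic points of bounded height and arbitrary degree. In contrast, we show that the correct exponent for pseudolines is exactly $1/2$. We also prove the colouring conjecture of Payne and Wood: any $n$ points in $\mathbb R^2$ with at most $\sqrt n$ on a line can be partitioned into $O(\sqrt n)$ sets in general position.

## 1. Introduction

A planar set is in *general position* if no three of its points are collinear. Let $\alpha(P)$ be the largest size of a subset of $P$ in general position. Erdős [E] asked how small $\alpha(P)$ can be if $|P|=n$ and no four points of $P$ are collinear. The best known bounds for this minimum are

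$$\Omega\big(\sqrt{n\log n}\big)\qquad\text{and}\qquad n^{5/6+o(1)},$$

due to Füredi [F] and to Balogh and Solymosi [BS], respectively. Roche-Newton [RN] obtained the upper exponent $4/5$ for the dual problem about lines, when parallel lines are allowed.

Payne and Wood [PW] studied sets with longer lines. They conjectured that $\alpha(P)=\Omega(\sqrt n)$ if at most $\sqrt n$ points are collinear. This was recently proved by Pham, Quang-Ham and Xue [PQX]. Payne and Wood also made the stronger conjecture that such a set can be partitioned into $O(\sqrt n)$ sets in general position, and proved the bound $O(\sqrt n\log^{3/2}n)$. Finally, they noted that the lower bounds for Erdős's original problem are purely combinatorial, and asked for a way to use the geometry [PW, Section 4].

Our main result is a power improvement of Füredi's bound for two classes of point sets.

**Theorem 1.** For every $C\ge1$ there are $c>0$ and $n_0$ with the following property. Let $P\subset\mathbb R^2$ consist of $n\ge n_0$ points, with at most $n^c$ on any line. Suppose that either

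* **(a)** all coordinates are rational, with numerators and denominators at most $n^C$ in absolute value; or
* **(b)** all coordinates are algebraic, of any degree, with absolute logarithmic Weil height at most $C$.

Then $\alpha(P)\ge n^{1/2+c}$.

Part (a) also applies to $n$-point subsets of $\{1,\dots,n^C\}^d$ with $d\le n$. Indeed, by the Schwartz–Zippel lemma, some $2\times d$ integer matrix with entries at most $n^3$ keeps all non-collinear triples non-collinear. In particular, it covers the sets of Balogh and Solymosi, so for large $C$ the exponent for class (a) lies in $(1/2,5/6]$.

The earlier lower bounds use only two facts: two points determine a line, and the Szemerédi–Trotter theorem. Both hold for pseudolines [S]. Our second theorem shows that no argument valid for pseudolines can give a power improvement.

We state it in dual form. A *pseudoline arrangement* is a finite family of graphs of continuous functions $\mathbb R\to\mathbb R$, any two of which meet exactly once and cross there.

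**Theorem 2.** For every $n$ there is an arrangement of $n$ pseudolines, no four concurrent, in which every subfamily with no three concurrent has size at most $\sqrt n\,e^{O(\sqrt{\log n})}$.

Füredi's lower bound holds for pseudolines, so the exponent $1/2$ is exact. The best previous exponent I know for this problem is $4/5$, obtained by bending the parallel lines of [RN]. Keller [K] reached the exponent $1/2$ for thin strips, where a point may lie in about $\log n/\log\log n$ strips.

Our third theorem settles the colouring conjecture. It has no arithmetic hypothesis and implies the planar theorem of [PQX].

**Theorem 3.** Every set of $n$ points in $\mathbb R^2$ with at most $s$ on a line can be partitioned into $O(s+\sqrt n)$ sets in general position.

This is optimal for $s\ge\sqrt n$, since $s$ collinear points need $s/2$ parts.

I have not been able to remove the height hypotheses from Theorem 1, so Erdős's problem for arbitrary real points remains open. The constant $c$ produced by the proof is very small.

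Logarithms are natural. A *collinear triple* is a set of three distinct collinear points. Both parts of Theorem 1 end with the following deletion argument.

**Lemma 4.** Fix $0<\varepsilon\le 1/100$ and let $n$ be large. Let $Q$ be a set of $m\ge n^{1-\varepsilon}/2$ points. Suppose that a random function $F:Q\to[0,n^{1/4}]$ satisfies $\mathbb EF(x)\ge1$ for all $x$, and

$$\sum_{\{x,y,z\}\text{ collinear}}\mathbb E\,F(x)F(y)F(z)\le n^{-5\varepsilon}m^2.$$

Then $\alpha(Q)\ge n^{1/2+\varepsilon}$.

*Proof.* Let $p=\frac12n^{5\varepsilon/2}m^{-1/2}\le n^{-1/4}$. Given $F$, keep each point $x$ independently with probability $pF(x)$. Then delete one point from each surviving collinear triple. The expected number of points left is at least

$$pm-p^3n^{-5\varepsilon}m^2=\tfrac34pm\ge\tfrac14n^{1/2+2\varepsilon}.\qquad\square$$

## 2. Rational points: proof of Theorem 1(a)

Represent each point in homogeneous coordinates by a fixed primitive vector of $\mathbb Z^3$. Its entries are at most $H=n^{2C}$ in absolute value. A collinear triple satisfies a relation

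$$\lambda x+\mu y+\nu z=0,$$

where $\lambda,\mu,\nu$ are nonzero integers with greatest common divisor $1$. The relation is unique up to sign. Call the triple *$k$-small* if $|\lambda|,|\mu|,|\nu|\le k$.

We first suppress the small triples without amplifying the others. We then show that almost all triples in a suitable large subset are small, unless many points lie on a curve of bounded degree.

### 2.1. Suppressing small triples

The next lemma combines Ruzsa's modelling trick [R] with a finite-field version of Behrend's sphere [B]. The same paraboloid is used in [RN].

**Lemma 5.** Let $Q$ be a finite set of rational points and let $k\ge2$ be an integer. There is a random function $F\ge0$ on $Q$ with $F=O(k^9)$ and $\mathbb EF(x)=1$ for all $x$, such that

$$\mathbb E\,F(x)F(y)F(z)=\begin{cases}O(1/k)&\text{for $k$-small collinear triples,}\\ O(1)&\text{for all collinear triples.}\end{cases}$$

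The implied constants are absolute.

*Proof.* Choose a prime $r\in[k^5,2k^5]$, a prime $\ell$ that is sufficiently large in terms of $Q$ and $k$, and a multiple $W$ of $r$ with $\ell/(4k)\le W\le\ell/(3k)$.

Let $U$ be a uniformly random $4\times3$ matrix over $\mathbb F_\ell$. Let $u(x)=(u_0,\dots,u_3)\in\{0,\dots,\ell-1\}^4$ represent $Ux$. Any two vectors of $Q$ are linearly independent modulo $\ell$, so the $u(x)$ are uniform and pairwise independent.

Call $x$ *admitted* if $u(x)\in[0,W)^4$ and $r\nmid u_0$. This has probability

$$\rho=(W/\ell)^4(1-1/r)=\Theta(k^{-4}).$$

For admitted $x$, put $\pi(x)=u_0^{-1}(u_1,u_2,u_3)\in\mathbb F_r^3$. Given that two points are admitted, their images are independent and uniform.

Fix a nonsquare $\kappa\in\mathbb F_r$ and let $N(t)=t_1^2-\kappa t_2^2$ on $\mathbb F_r^3$. Let $L:\mathbb F_r^3\to\mathbb F_r$ be an independent, uniformly random affine function. Put

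$$S=\{x\text{ admitted}:N(\pi(x))=L(\pi(x))\},\qquad \delta=\rho/r,\qquad F=\mathbf 1_S/\delta.$$

Then $\mathbb EF(x)=1$ and $F=O(k^9)$. Fix a collinear triple $x,y,z$. We split the event $x,y,z\in S$ into three cases.

*Case 1: two of the images coincide.* The probability that some two of the points are admitted and have equal images is at most $3\rho^2r^{-3}$. The condition on $L$ then has probability at most $r^{-1}$.

*Case 2: the images are distinct and collinear.* The restriction of $N-L$ to their line has three zeros, so its quadratic coefficient vanishes. Since $\kappa$ is a nonsquare, $\pi(x)$ and $\pi(y)$ agree in their first two coordinates. This has probability at most $\rho^2r^{-2}$. The conditions on $L$ then have probability at most $r^{-2}$.

Together, these two cases contribute at most

$$4\rho^2r^{-4}=\frac{4\delta^3}{\rho r}=O(\delta^3/k).$$

*Case 3: the images are affinely independent.* This cannot happen for a $k$-small triple. Indeed, each coordinate of $\lambda u(x)+\mu u(y)+\nu u(z)$ is divisible by $\ell$ and is smaller than $3kW\le\ell$ in absolute value. So this vector is zero, and reduction modulo $r>k$ shows that the images are affinely dependent.

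Suppose instead that $|\nu|>k$ is the largest coefficient. In each of the four coordinates, the entries $(v_1,v_2,v_3)$ of $u(x),u(y),u(z)$ are uniform among the $\ell^2$ solutions of $\lambda v_1+\mu v_2+\nu v_3\equiv0\pmod\ell$. If all three lie in $[0,W)$, then

$$\lambda v_1+\mu v_2+\nu v_3=j\ell\quad\text{with}\quad |j|\le|\nu|/k.$$

There are at most $3|\nu|/k$ choices of $j$. For each, we need $\lambda v_1+\mu v_2\equiv j\ell\pmod{|\nu|}$. Since $\gcd(\lambda,\mu,\nu)=1$, this congruence has at most $(W+|\nu|)^2/|\nu|\le4W^2/|\nu|$ solutions in $[0,W)^2$.

Thus each coordinate succeeds with probability $O(k^{-3})$. The four coordinates are independent, so all three points are admitted with probability $O(k^{-12})=O(\rho^3)$. For affinely independent images, the conditions on $L$ have probability $r^{-3}$. Hence this case contributes $O(\delta^3)$. $\square$

### 2.2. A determinant inequality

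Let $\Lambda\subseteq\mathbb Z^3$ be a lattice of finite index. The vectors of $P\cap\Lambda$ are primitive in $\Lambda$. For $x,y\in P\cap\Lambda$, let $g(x,y)$ be the greatest common divisor of the $2\times2$ minors of $(x,y)$, written in a basis of $\Lambda$. This does not depend on the basis, and $g(x,x)=0$. Write

$$x\sim_qy\quad\text{if}\quad \mathbb Zx+q\Lambda=\mathbb Zy+q\Lambda.$$

Taking $x$ as the first basis vector shows that

$$x\sim_qy\iff q\mid g(x,y),\qquad [\Lambda:\mathbb Zx+q\Lambda]=q^2.\tag{1}$$

In particular, $g(x,y)$ divides every entry of the ordinary cross product $x\times y$. So $g(x,y)\le2H^2$.

For a collinear triple, choose a basis of $\Lambda$ whose first two vectors span the plane containing it. Cramer's rule gives

$$\pm g(y,z)\,x\pm g(x,z)\,y\pm g(x,y)\,z=0.\tag{2}$$

So a collinear triple is $k$-small whenever its three values of $g$ are at most $k$.

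The next lemma is a form of the determinant method of Bombieri and Pila [BP] and Heath-Brown [HB]. As in Helfgott and Venkatesh [HV], it uses many primes at once.

**Lemma 6.** Let $D=\binom{e+2}2$. Suppose that no nonzero form of degree $e$ vanishes at all of $x_1,\dots,x_D\in P\cap\Lambda$. Then, with $g_{ij}=g(x_i,x_j)$,

$$\prod_{i<j}g_{ij}\le D!\,H^{eD}\prod_{i<j<l}\gcd(g_{ij},g_{il}).$$

*Proof.* Let $\Delta\ne0$ be the determinant whose $i$th row lists the monomials of degree $e$ in the $\Lambda$-coordinates of $x_i$. The standard coordinates are integer linear forms in the $\Lambda$-coordinates. The corresponding determinant in standard coordinates is therefore a nonzero integer multiple of $\Delta$. Hence $|\Delta|\le D!H^{eD}$.

Fix a prime $p$, with valuation $v_p$. Put $m_1=0$ and $m_i=\max_{j<i}v_p(g_{ij})$ for $i\ge2$. By (1), each row $i\ge2$ is congruent modulo $p^{m_i}$ to a multiple of an earlier row. Subtracting these multiples, starting with the last row, gives

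$$v_p(\Delta)\ge\sum_i m_i=\sum_{s\ge1}\sum_Z(|Z|-1).$$

Here $Z$ runs over the classes of $\sim_{p^s}$ on $\{x_1,\dots,x_D\}$. The equality holds because $m_i\ge s$ exactly when $x_i$ is not the first member of its class.

For every $t\ge1$ we have $\binom t2-\binom t3=t-1-\binom{t-1}3\le t-1$. Therefore

$$v_p(\Delta)\ge\sum_{i<j}v_p(g_{ij})-\sum_{i<j<l}v_p\big(\gcd(g_{ij},g_{il})\big).$$

Combining these inequalities over all primes proves the lemma. $\square$

### 2.3. Completing the proof

Choose an integer $e\ge2000C$ for which $D=\binom{e+2}2$ is even. Set

$$k=\lceil n^{1/40}\rceil,\quad R=k^{1/D},\quad J=\lceil121CD\rceil,\quad \varepsilon_j=\frac{(2D^2)^{j-J}}{1000}\quad(0\le j\le J),$$

and take $c=\varepsilon_0$.

**Curves.** A real plane curve of degree at most $e$ is contained in a union of $O_e(1)$ points, lines and strictly convex arcs. To see this, cut its nonlinear components at their singular points, inflection points and vertical tangents, and apply Bézout's theorem.

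If such a curve contains $n^{3/4}$ points of $P$, then one of the arcs contains $\Omega_e(n^{3/4})$ of them. These points are in general position, and we are done. So assume that there is no such curve.

**Choosing the lattice.** Let $j\le J$ be maximal such that some lattice $\Lambda$ of index at least $R^{2j}$ contains at least $n^{1-\varepsilon_j}$ vectors of $P$. The value $j=0$ qualifies. Any such lattice contains three independent vectors of $P$, so its index is at most $6H^3<R^{2J}$. Hence $j<J$.

Put $\varepsilon=\varepsilon_j$, $Q=P\cap\Lambda$ and $m=|Q|\ge n^{1-\varepsilon}$. By (1) and the maximality of $j$,

$$\text{for }q>R,\text{ each class of }\sim_q\text{ in }Q\text{ has at most }n^{-(2D^2-1)\varepsilon}m\text{ points.}\tag{3}$$

**Few pairs have large $g$.** Let $\theta$ be the probability that $g(x,y)>k$ for independent uniform $x,y\in Q$. Choose $x_1,\dots,x_D\in Q$ independently and uniformly. Let $\mathcal A$ be the event that $g_{ij}>k$ whenever $i\le D/2<j$. Two applications of Jensen's inequality give

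$$\mathbb P(\mathcal A)\ge\theta^{D^2/4}.$$

We claim that on $\mathcal A$ at least one of the following holds:

1. a nonzero form of degree $e$ vanishes at all the $x_i$;
2. the $x_i$ are distinct, and $\gcd(g_{ij},g_{il})>R$ for some $i<j<l$.

If the first fails, then the points are distinct. If the second fails too, Lemma 6 gives

$$k^{D^2/4}\le D!\,H^{eD}R^{D^3/6}\le D!\,k^{80CeD+D^2/6}.$$

This is false for large $n$, because $D>1000Ce$. The claim follows.

In the first event, some row of the matrix of monomials lies in the span of the earlier rows. Given the earlier points, this places the new point on a fixed curve of degree at most $e$. The first event therefore has probability at most $Dn^{3/4}/m\le n^{-1/5}$.

For the second event, fix $x_i\ne x_j$. The integer $g_{ij}\le2H^2$ has $n^{o(1)}$ divisors. We need $x_l\sim_qx_i$ for one of its divisors $q>R$. By (3), the second event has probability at most $n^{-(2D^2-1)\varepsilon+o(1)}$.

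Since $2D^2\varepsilon\le1/1000$, we conclude that $\theta^{D^2/4}\le n^{-(2D^2-1)\varepsilon+o(1)}$. Thus $\theta\le n^{-7\varepsilon}$ for large $n$.

**Conclusion.** Each pair lies in at most $n^c\le n^\varepsilon$ collinear triples. So $Q$ has at most $n^\varepsilon m^2$ collinear triples, and by (2) at most $n^\varepsilon\theta m^2$ of them are not $k$-small. The function $F$ of Lemma 5 satisfies $F\le n^{1/4}$ and

$$\sum_{\{x,y,z\}\text{ collinear}}\mathbb E\,F(x)F(y)F(z)=O\big(n^\varepsilon m^2(k^{-1}+\theta)\big)=O(n^{-6\varepsilon}m^2).$$

Lemma 4 gives $\alpha(P)\ge n^{1/2+\varepsilon}\ge n^{1/2+c}$. $\square$

## 3. Algebraic points: proof of Theorem 1(b)

Every Galois conjugate of $P$ has the same collinear triples. We gain a constant factor from one random conjugate, and then multiply the gains from about $\log n$ independent choices.

### 3.1. Detecting collinearity by bounded functions

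Fix a number field containing all the coordinates, and let $\sigma$ be a uniformly random embedding of it into $\mathbb C$. For $x=(x_1,x_2)\in P$, let $x^\sigma\in\mathbb C^3$ be the vector $(1,\sigma x_1,\sigma x_2)$ normalized to length one.

We use these standard properties of the absolute logarithmic height $h$:

$$\mathbb E_\sigma\log^+|\sigma\xi|\le h(\xi),\qquad h(1/\xi)=h(\xi),$$

$$h(\xi\xi')\le h(\xi)+h(\xi'),\qquad h(\xi\pm\xi')\le h(\xi)+h(\xi')+\log2.$$

For three non-collinear points, the determinant of the unnormalized vectors is nonzero and has height $O(C)$. Hence $\mathbb E_\sigma\log|\det(x^\sigma,y^\sigma,z^\sigma)|\ge-O(C)$. By Jensen's inequality,

$$\mathbb E_\sigma|\det(x^\sigma,y^\sigma,z^\sigma)|^2\ge e^{-O(C)}.$$

For a collinear triple, this expectation is zero.

For $x,y,z\in\mathbb C^3$, the number $|\det(x,y,z)|^2$ is the coefficient of $t_1t_2t_3$ in $\det(t_1xx^*+t_2yy^*+t_3zz^*)$. The determinant is a real cubic form on the space of Hermitian matrices, and every real cubic form is a finite sum of cubes of real linear forms. So there are fixed real linear forms $\lambda_i$ with

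$$|\det(x,y,z)|^2=\sum_i\lambda_i(xx^*)\lambda_i(yy^*)\lambda_i(zz^*).$$

Let $\Omega$ be the uniform probability space of pairs $(\sigma,i)$. Define $f_x(\sigma,i)$ to be $\lambda_i(x^\sigma(x^\sigma)^*)$ times a small positive absolute constant. We obtain functions $f_x:\Omega\to[-\frac14,\frac14]$ and a constant $\beta=\beta(C)\in(0,1)$ such that

$$\mathbb Ef_xf_yf_z=0\ \text{ if }x,y,z\text{ are collinear},\qquad \mathbb Ef_xf_yf_z\ge\beta\ \text{ otherwise.}\tag{4}$$

Inner products and norms below are those of $L^2(\Omega)$.

### 3.2. Centring the functions

Put

$$\eta=\beta/100,\qquad A=50/\beta,\qquad J=\lceil\eta^{-2}\rceil,\qquad\varepsilon_j=A^{j-J}/10,\qquad c=\varepsilon_0.$$

Let $j\le J$ be maximal such that, for some $\phi:\Omega\to\mathbb R$, the set

$$Q_0=\{x\in P:\ \|f_x\|^2-\|f_x-\phi\|^2\ge j\eta^2\}$$

has at least $n^{1-\varepsilon_j}$ points. The value $j=0$ qualifies, with $\phi=0$. Since $\|f_x\|^2\le1/16$, we have $j<J$. Truncating $\phi$ to $[-\frac14,\frac14]$ can only enlarge $Q_0$, so we may assume $|\phi|\le\frac14$. Write $\varepsilon=\varepsilon_j$ and $u_x=f_x-\phi$. Then $|u_x|\le\frac12$.

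If $\|\psi\|\le1$ and $\langle u_x,\psi\rangle\ge\eta$, then $\|u_x-\eta\psi\|^2\le\|u_x\|^2-\eta^2$. Applying the maximality of $j$ to $\phi\pm\eta\psi$ gives

$$\#\{x\in Q_0:|\langle u_x,\psi\rangle|\ge\eta\}\le2n^{1-A\varepsilon}\qquad\text{whenever }\|\psi\|\le1.\tag{5}$$

Delete the points counted in (5) for $\psi=1$ and for $\psi=\phi^2$. This leaves a set $Q$ of $m\ge n^{1-\varepsilon}/2$ points.

Call a pair in $Q$ *bad* if $|\langle u_x,u_y\rangle|\ge\eta$ or $|\langle u_x,\phi u_y\rangle|\ge\eta$. By (5), each point lies in at most $4n^{1-A\varepsilon}$ bad pairs. For a triple with no bad pair, expanding $f_x=\phi+u_x$ gives

$$\big|\mathbb Ef_xf_yf_z-\mathbb E\phi^3-\mathbb Eu_xu_yu_z\big|\le6\eta.\tag{6}$$

Choose a pair $x,y$ that is not bad. By (5) with $\psi=u_xu_y$, we can choose $z\in Q$ off their line so that the triple has no bad pair and $|\mathbb Eu_xu_yu_z|<\eta$. Then (4) and (6) give $\mathbb E\phi^3\ge\beta-7\eta$.

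Applying (4) and (6) again, every collinear triple with no bad pair satisfies $\mathbb Eu_xu_yu_z\le-\beta+13\eta$. Hence it satisfies

$$\mathbb E(1+u_x)(1+u_y)(1+u_z)\le1-\beta+19\eta\le(1-\eta)^3e^{-\beta/2}.\tag{7}$$

### 3.3. Multiplying the gains

Take $t=\lceil14\varepsilon\beta^{-1}\log n\rceil$ independent samples $\omega_1,\dots,\omega_t\in\Omega$, and put

$$F(x)=\prod_{i=1}^t\frac{1+u_x(\omega_i)}{1-\eta}.$$

Then $\mathbb EF(x)\ge1$. Also $0\le F\le2^t\le2n^{10\varepsilon/\beta}\le n^{1/4}$, because $A\varepsilon\le1/10$.

We estimate the sum in Lemma 4. By (7), the collinear triples with no bad pair contribute at most

$$n^\varepsilon m^2e^{-\beta t/2}\le n^{-6\varepsilon}m^2.$$

The other collinear triples contribute at most

$$n^\varepsilon\cdot4mn^{1-A\varepsilon}\cdot8^t\le64\,m^2n^{2\varepsilon-20\varepsilon/\beta}=O(n^{-6\varepsilon}m^2).$$

Lemma 4 completes the proof of Theorem 1. $\square$

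## 4. Pseudolines: proof of Theorem 2

We prescribe the vertical order of the curves at a sequence of times. A pigeonhole argument will force every large subfamily to have many chances of forming a triple point.

Let $h$ be a large integer, and put

$$K=2^h,\qquad T=K^6,\qquad M=hTK^h,\qquad n=K^hM.$$

The curves, which we call *wires*, are labelled by integer pairs $(a,b)$ with $0\le a<K^h$ and $0\le b<M$.

### 4.1. Moves, bundles and groups

Wire $(a,b)$ starts at *altitude* $b$. For $0\le i<h$, a *move of level $i$* adds $\lfloor a/K^i\rfloor$ to the altitude of every wire $(a,b)$.

Form a forest with $T$ roots at level $0$, in which each node of level $i<h-1$ has $K$ children at level $i+1$. Traverse it depth first, and make a move of the corresponding level on first visiting each node. We identify moves with nodes. There are $TK^i$ moves of level $i$, each adding less than $K^{h-i}$. So all altitudes stay in $[0,2M)$.

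Consider the situation just after a move $e$ of level $i$.

* A *bundle* at $e$ is a class of wires with equal altitude and equal $\lfloor a/K^i\rfloor$.
* A *group* at $e$ is a class of wires with equal altitude and equal $\lfloor a/K^{i+1}\rfloor$.

Wires with the same $a$ always have different altitudes, so a bundle has at most $K^i$ wires. A group consists of at most $K$ bundles.

Moves of level greater than $i$ add the same amount to wires with equal $\lfloor a/K^{i+1}\rfloor$. Consequently,

$$\text{the groups at }e\text{ are exactly the bundles at any child of }e.\tag{8}$$

### 4.2. Drawing the arrangement

Let $\sigma_e^+$ order the wires from bottom to top by their altitude after move $e$, with ties broken by increasing $a$. Define the initial order $\sigma_0$ in the same way. Groups and bundles are intervals of $\sigma_e^+$. Obtain $\sigma_e^-$ from $\sigma_e^+$ by reversing the order of the bundles inside each group, keeping the order inside each bundle. Listing the moves in time order gives the sequence

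$$\sigma_0,\ \sigma_{1}^-,\ \sigma_{1}^+,\ \sigma_{2}^-,\ \sigma_{2}^+,\ \dots.$$

*Each pair of wires changes order at most once in this sequence.* Wires with equal $a$ never change order. Take wires $w,w'$ with $a>a'$, and let $d$ be the altitude of $w$ minus that of $w'$. Then $d$ never decreases.

The wire $w$ is above $w'$ exactly when $d\ge0$, with one exception: it is below $w'$ in $\sigma_e^-$ if they lie in different bundles of the same group. In that case $d=0$, and the move $e$ has just increased $d$. So $d$ was negative before, and $w$ was below $w'$ in every earlier order. This proves the claim.

We now draw the wires from left to right. We reach each $\sigma_e^-$ from the preceding order by simple crossings, crossing only the pairs that must change order. To pass from $\sigma_e^-$ to $\sigma_e^+$, we insert a small straight-line arrangement for each group. Each bundle is drawn as a family of parallel lines in its given order, with slopes increasing with $\lfloor a/K^i\rfloor$. Read from left to right, this reverses the order of the bundles, as required.

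If a group has at least three bundles, choose three of them uniformly at random. Assign the slopes so that these three have slopes $-1,0,1$. Number the wires in each chosen bundle by $1,2,\dots$ from the bottom. Draw the wires numbered $u,v,w$ in the respective bundles as

$$y=-t+2u,\qquad y=v+r,\qquad y=t+2w,$$

where $r$ is uniform in $\{1-K^i,\dots,2K^i\}$. These three wires are concurrent exactly when $r=u+w-v$. All other intercepts are chosen generically, so that they create no further concurrences. The random choices are independent over all groups and moves.

At the far right, use simple crossings to reach the reverse of $\sigma_0$, crossing just the pairs that have not yet crossed. The result is a pseudoline arrangement with no four concurrent. At a move of level $i$, any three wires from different bundles of one group become concurrent with probability at least

$$\frac1{3K^{i+3}}.\tag{9}$$

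### 4.3. Large subfamilies contain triple points

Fix a set $A$ of $4KM$ wires. Let $X_e$ be the number of groups at $e$ in which $A$ meets at least three bundles. These numbers do not depend on the random choices.

Take a path $e_0,\dots,e_{h-1}$ from a root to a leaf. For $i<h$, let $N_i$ count the bundles at $e_i$ that meet $A$. Let $N_h$ count the groups at $e_{h-1}$ that meet $A$. Then $N_0=|A|$ and $N_h\le2M$. By (8),

$$N_i\le2N_{i+1}+KX_{e_i}.$$

Iterating, and using $2^h=K$, gives $4KM\le2KM+K^2\sum_iX_{e_i}$. Thus $\sum_iX_{e_i}\ge2M/K$ on every such path.

A node $e$ of level $i(e)$ lies on a uniformly random path with probability $1/(TK^{i(e)})$. Averaging over paths gives

$$\sum_eX_eK^{-i(e)}\ge2TM/K.$$

By (9) and independence, the probability that $A$ has no three concurrent wires is at most

$$\exp\Big(-\frac{2TM}{3K^4}\Big)=\exp\big(-\tfrac23K^2M\big).$$

There are at most $\exp(4KM\log n)$ choices of $A$, and $\log n=\Theta(h^2)=o(K)$. So with positive probability every such $A$ contains three concurrent wires. Finally,

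$$4KM=4\sqrt h\,K^4\sqrt n=\sqrt n\,e^{O(\sqrt{\log n})}.$$

The values of $n$ for consecutive $h$ have ratio $e^{O(h)}$. Deleting wires therefore gives the theorem for all $n$. $\square$

## 5. The colouring conjecture: proof of Theorem 3

Simply iterating the theorem of [PQX] is not enough, since the number of remaining points can fall while the longest line stays long. We construct a random general-position set that contains *every* point with the right probability, including points that lie in many collinear triples.

### 5.1. An ordered selection lemma

A hypergraph is *linear* if any two edges share at most one vertex. A *triangle* consists of three edges meeting pairwise in three distinct vertices, called its *corners*. Call a set *independent* if it meets every edge in at most two vertices. If the vertices are ordered, the *back-degree* of $v$ is the number of triples that lie inside an edge and have last vertex $v$.

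The process below is the capped version, from [PQX], of the process of Martinsson and Steiner [MS]. The quantities $G$ and $\Phi$ are also adapted from [PQX]. We need a bound only on the back-degrees, and we analyse the process by a change of measure.

**Lemma 7.** Fix $K\ge1$, put $\gamma=1/(100K)$, and let $m$ be large. Consider a finite ordered linear hypergraph with no triangles, edges of size at most $m$, and back-degrees at most $Km^2\log m$. It has a random independent set that contains each vertex with probability at least $\gamma/(2m)$.

*Proof.* Give each vertex the initial weight $a=\gamma/m$, and put $\tau=m^{-1/2}$. Process the vertices in order. The current vertex $x$ *affects* a later vertex $u$ if some edge contains $x$, $u$ and an already selected vertex.

Select $x$ with probability equal to its current weight $w_x$. If $x$ is selected, set all affected weights to zero. Otherwise, replace each affected weight $w_u$ by $\min\{w_u/(1-w_x),\tau\}$. The selected set $I$ is independent.

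Fix a vertex $v$, and run the process on the vertices before $v$. Let $\mathbb P^*$ be the law of the modified process in which vertices affecting $v$ are always rejected. Put

$$Z=\prod_{x\text{ affects }v}(1-w_x)^{-1},$$

with each weight taken when its vertex is processed. The original probability of a history in which all vertices affecting $v$ are rejected equals its $\mathbb P^*$-probability divided by $Z$. Such a history gives $v$ the final weight $\min\{aZ,\tau\}$. Therefore

$$\mathbb P(v\in I)=\mathbb E^*\min\{a,\tau/Z\}\ge a\,\mathbb P^*(Z\le\sqrt m).\tag{10}$$

From now on we work under $\mathbb P^*$. Fix an edge $B\ni v$ with $b\ge2$ vertices before $v$. At most one of them is ever selected. Let $U$ be the set of those not yet processed, and define

$$M=\sum_{u\in U}w_u,\qquad G=\prod_{u\in U}(1+w_u/\tau),$$

$$\Phi=\begin{cases}2\sum_{\{u,u'\}\subseteq U}w_uw_{u'}&\text{if no vertex of $B$ has been selected,}\\ 2M&\text{otherwise.}\end{cases}$$

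Let $Y_B$ be the running total of the weights of the vertices of $B$ that have affected $v$. Stop all these quantities the first time that $M>1/8$. We claim that $G$ and $\Phi+Y_B$ are supermartingales. Let $x$ be the current vertex, and let $w$ be its weight.

*Suppose $x\notin B$.* Since there are no triangles, $x$ affects at most one vertex of $B$. If that vertex lies in $U$, then $x$ does not affect $v$. The step is then unmodified, and the affected weight does not increase in expectation. Both $G$ and $\Phi$ are affine and nondecreasing in each single weight, so the claim holds at this step.

*Suppose $x\in B$ and no vertex of $B$ has been selected.* Then $x$ affects no vertex of $B$, and $G$ just loses a factor. With $U'=U\setminus\{x\}$, the expected new value of $\Phi$ is

$$2(1-w)\sum_{\{u,u'\}\subseteq U'}w_uw_{u'}+2w\sum_{u\in U'}w_u\le\Phi.$$

*Suppose $x\in B$ and a vertex of $B$ has been selected.* Then $x$ is rejected, and $Y_B$ increases by $w$. The new value of $M$ is at most $(M-w)/(1-w)\le M-w/2$. So $\Phi+Y_B$ does not increase. The change in $\log G$ is at most $-w/(2\tau)+2wM/\tau\le0$.

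This proves the claim. Initially $G\le e^{\gamma/\tau}$, and always $G\ge2^{M/\tau}$. So $B$ is stopped with probability at most

$$e^{\gamma/\tau}2^{-1/(8\tau)}\le e^{-\sqrt m/20}.$$

Also, the stopped value of $Y_B$ has expectation at most $2a^2\binom b2$.

There are at most $Km^2\log m$ such edges $B$, and these expectations sum to at most $2K\gamma^2\log m$. If no edge is stopped, then $\log Z\le2\sum_BY_B$. Markov's inequality now gives

$$\mathbb P^*(Z>\sqrt m)\le8K\gamma^2+o(1)<\tfrac12.$$

Together with (10), this proves the lemma. $\square$

### 5.2. Covering every point

We use two known counting results.

* **[PW, Lemma 2.1].** Any $t$ points with at most $q$ on a line span $O(t^2\log q+tq^2)$ collinear triples.
* **[PQX, Lemma 8].** Suppose that every point lies in at most $D$ collinear triples. For a fixed point $v$, there are at most $14D^{7/3}$ choices of five further distinct points such that $\{v,u,u'\}$, $\{v,x,y\}$ and $\{u,x,y'\}$ are collinear triples on three distinct lines.

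**Lemma 8.** There is an absolute constant $c_1>0$ such that the following holds for large $q$. If $|P|\le q^2$ and at most $q$ points of $P$ are collinear, then some random general-position subset contains each point of $P$ with probability at least $c_1/q$.

*Proof.* Put $D=q^2\log^2q$. Let $P_2$ consist of the points in more than $D$ collinear triples, and let $P_1=P\setminus P_2$. It suffices to treat the two parts separately and then toss a coin between them.

By the first counting result, $|P_2|=O(q^2/\log q)$. By the same result, every nonempty subset of $P_2$ has a point lying in $O(q^2)$ of its collinear triples. Repeatedly placing such a point last gives an order of $P_2$ with back-degrees $O(q^2)$. Sample each point with probability $c_2/q$, for a small constant $c_2$, and delete the last point of every sampled collinear triple. Each point survives with probability at least $c_2/(2q)$.

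In the same way, order $P_1$ with back-degrees $O(q^2\log q)$. Sample its points independently with probability $p=q^{-19/20}$, and put $m=4pq$. Form the linear hypergraph whose edges are the maximal collinear sets of at least three sampled points. Delete a sampled point $v$ if any of the following holds. The probabilities are conditional on $v$ being sampled.

1. It lies in an edge of size greater than $m$. By Chernoff's bound, this has probability at most $q^2e^{-\Omega(m)}=o(1)$.
2. Its back-degree exceeds $Km^2\log m$. By Markov's inequality, this has probability at most $1/4$ if $K$ is a large absolute constant.
3. It is a corner of a triangle. By the second counting result, this has probability at most $14D^{7/3}p^5=q^{-1/12+o(1)}$.

Each point of $P_1$ remains with probability at least $p/2$, and Lemma 7 applies to what remains. So each point is selected with probability at least $(p/2)\gamma/(2m)=\gamma/(16q)$. $\square$

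### 5.3. Completing the colouring

Let $P$ and $q$ be as in Lemma 8. Take $\lceil10q/c_1\rceil$ independent copies of the random set. Each point is left uncovered with probability at most $e^{-10}$. So with probability at least $1/2$, at most $q^2/4$ points are uncovered.

On a fixed line, the number of uncovered points has mean at most $e^{-10}q$. Changing one of the random sets changes this number by at most $2$. By the bounded differences inequality, it exceeds $q/2$ with probability $e^{-\Omega(q)}$. There are at most $q^4$ lines to consider.

Hence we can remove $O(q)$ sets in general position so that the remaining points satisfy the same hypotheses with $q/2$ in place of $q$. Start with $q=\max\{s,\sqrt n\}$ and repeat until $q$ is bounded. Then put each remaining point in a part of its own. The total number of parts is $O(q+q/2+\cdots)=O(s+\sqrt n)$. $\square$
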